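\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem*{theorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\DeclareMathOperator{\homeo}{Homeo}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\mcg}{MCG}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\inte}{int}
\newcommand{\fc}{\mathcal C^\dagger(S)}
\newcommand{\cc}{\mathcal C(S)}
\newcommand{\dd}{d^\dagger}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\head}[1]{\medskip\noindent\textit{#1.}\ }
\setlist{noitemsep,topsep=3pt}
\title{Quasi-isometries of surface homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
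\noindent We study the large-scale geometry of the homeomorphism group of a closed orientable surface of genus at least 2. Using fine curve graphs, we show that every quasi-isometry of this group is a uniformly bounded distance from left multiplication by a unique homeomorphism.
\end{abstract}

\section{Introduction}

Let $S=S_g$ be the closed oriented connected surface of genus $g$. Cover $S$ by the interiors of finitely many small closed disks. The homeomorphisms supported in one of these disks generate the identity component $\homeo_0(S)$. Together with representatives of finitely many generators of the mapping class group $\mcg^\pm(S)$, they generate $\homeo(S)$. We give $\homeo(S)$ the resulting left-invariant word metric. By work of Mann--Rosendal \cite{MR}, its quasi-isometry type depends only on the topological group $\homeo(S)$.

Let $\QI(X)$ be the group of quasi-isometries of a metric space $X$, up to bounded distance. A group acts on itself isometrically by left multiplication. Our main result is that $\homeo(S)$ has no other large-scale symmetries.

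\begin{theorem}
Let $g\geq2$. Left multiplication defines an isomorphism
$$\eta:\homeo(S_g)\longrightarrow\QI(\homeo(S_g)).$$
More precisely, for every $K$ there is $C=C(K,g)$ such that each $(K,K)$-quasi-isometry of $\homeo(S_g)$ is within distance $C$ of left multiplication by a unique homeomorphism.
\end{theorem}

This describes all groups that have the same large-scale geometry as $\homeo(S_g)$.

\begin{corollary}
Let $g\geq2$, and let a group $H$ act by isometries on a metric space $X$. For every quasi-isometry $\Phi:X\to\homeo(S_g)$ there is a unique homomorphism $\rho:H\to\homeo(S_g)$ with
$$\sup_{h\in H,\ x\in X}d\big(\Phi(hx),\rho(h)\Phi(x)\big)<\infty.$$
In particular, a group with a left-invariant metric is quasi-isometric to $\homeo(S_g)$ if and only if it admits a homomorphism to $\homeo(S_g)$ that is a quasi-isometry.
\end{corollary}

Section~\ref{related} places the theorem among earlier results, and Section~\ref{overview} describes the proof.

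\subsection{Related work}\label{related}

\subsubsection*{Rigidity of mapping class groups}

Ivanov \cite{Ivanov} proved that automorphisms of the curve complex $\cc$ come from mapping classes. A central application is the quasi-isometric rigidity of $\mcg^\pm(S)$, due to Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham}. Our theorem is its counterpart for the whole homeomorphism group, and we use their result in the proof. Their theorem recovers a homeomorphism up to isotopy, while ours recovers it pointwise. For example, the hyperelliptic involution of $S_2$ is trivial in $\QI(\mcg^\pm(S_2))$ but not in $\QI(\homeo(S_2))$.

\subsubsection*{Fine curve graphs and homeomorphism groups}

The fine curve graph $\fc$ has a vertex for each essential simple closed curve, and edges record disjointness. Bowden--Hensel--Webb \cite{BHW} proved that it is hyperbolic. Long--Margalit--Pham--Verberne--Yao \cite{LMPVY} identified its automorphism group with $\homeo(S)$. When the regularity of the curves is restricted, the group changes \cite{LRW,Booth,BNV}. For $C^k$ curves, Booth \cite{Booth} obtained the group $\homeo^k(S)$ of homeomorphisms preserving such curves, and asked for a fine version of Ivanov's metaconjecture that accommodates all of these groups.

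The Corollary is a large-scale statement of this kind, for objects quasi-isometric to $\homeo(S)$. Every automorphism of such an object is a bounded distance from a homeomorphism. Regularity plays no role here: $\diff^k(S)$ and $\homeo^k(S)$ are dense in $\homeo(S)$, so with the restricted metric each has quasi-isometry group $\homeo(S)$.

Whittaker \cite{Whittaker} showed that group automorphisms of $\homeo(S)$ are inner. On the metric side, Militon \cite{Militon} computed the word metric on $\homeo_0(S)$ in terms of the universal cover. Mann--Rosendal \cite{MR} showed that $\homeo_0(S)$ contains a quasi-isometric copy of the Banach space $C([0,1])$, and hence of every separable metric space. Subsurface projections in the fine setting have been studied in \cite{LT,JL}. We construct the version that we need from the beginning.

Our proof uses two disjoint subsurfaces carrying pseudo-Anosov mapping classes, so it leaves open the following.

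\medskip
\noindent\textbf{Question: }\textit{Are $\homeo(S_1)$ and the groups $\homeo_0(S_g)$, for $g\geq1$, quasi-isometrically rigid?}

\subsection{Overview of the proof and paper outline}\label{overview}

Write $G=\homeo(S)$, $G_0=\homeo_0(S)$, and $\Gamma=G/G_0$. We first show that a quasi-isometry respects the fibers of $G\to\Gamma$, and then study it along pseudo-Anosov axes. This division of the problem follows work on extensions of surface groups \cite{FM,Mosher}.

\subsubsection*{Step 1: Projections}
In Section~\ref{proj} we project $G$ to the homeomorphism groups of subsurfaces, in the spirit of Masur--Minsky \cite{MM}. In Section~\ref{large} we show that two distant points on a quasi-isometrically embedded circle have a large projection to some proper subsurface.

\subsubsection*{Step 2: Isotopy classes}
In Section~\ref{fibers} we show that quasi-isometries coarsely preserve the cosets of $G_0$.

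\head{Key difference: No top-dimensional flats} The proof for $\Gamma$ starts from flats of maximal dimension. In $G$, Dehn twists about parallel curves span flats of every dimension. Instead, we assign a homology class of $\cc$ to each large embedded copy of $S^{2g-2}\times S^2$ in $G$. This class does not change when the embedding is deformed, and it records where the embedding lies over $\Gamma$. Isotopies supply the deformations.

\subsubsection*{Step 3: The homeomorphism}
In Section~\ref{points} we build a homeomorphism from a quasi-isometry that preserves each coset.

\head{Key difference: Removing bounded errors} A bounded error in $G$ can move a point anywhere on $S$. We remove the error by traveling to infinity along two commuting pseudo-Anosov maps of complementary subsurfaces. In the limit we obtain an exact order relation on curves, and this order determines a homeomorphism.

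\medskip
Section~\ref{finish} combines these steps.

\head{Conventions} From now on $g\geq2$. Brackets denote isotopy classes, and $\dd$ is the distance in $\fc$. A $K$-quasi-isometry has both constants equal to $K$. A quantity is \emph{bounded} if it is at most a constant depending only on $S$ and the stated parameters. The letter $C$ denotes such a constant, and $x\approx y$ means that $d(x,y)$ is bounded. In Sections~\ref{proj}--\ref{fibers}, whenever finitely many curves, graphs, or subsurfaces are in play, we perturb them to be piecewise smooth and in general position. This preserves disjointness and changes our estimates by bounded amounts.

\section{Constructing fine subsurface projections}\label{proj}

A \emph{domain} is a compact connected subsurface of $S$ whose boundary curves are essential. It is \emph{proper} if it is not $S$. A \emph{subdomain} of $Y$ is either $Y$ or a domain in its interior. The \emph{complexity} $\xi(Y)$ is three times the genus plus the number of boundary curves. Annuli have complexity 2, and a subdomain that is not isotopic to $Y$ has smaller complexity than $Y$.

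For each domain $Y$ we will define a space of markings $M(Y)$, with $M(S)=G$. For each subdomain $Z$ we will define two projection distances on $M(Y)$. The first, $d_Z$, is measured in $M(Z)$. The second, $\dd_Z$, is measured in a fine graph of arcs and curves in $Z$. We have $\dd_S(x,y)=\dd(xo,yo)$ for a fixed nonseparating curve $o$. This section proves the following estimate.

\begin{prop}\label{descent}
For every $k$ there is $C$ with the following property. Let $x,y\in M(Y)$ satisfy $\dd_Y(x,y)\leq k$. If $Y$ is an annulus, then $d(x,y)\leq C$. Otherwise there is a subdomain $Z$ with $\xi(Z)<\xi(Y)$ and
$$d(x,y)\leq C\,d_Z(x,y)+C.$$
When $Y=S$, we may also require that $\dd(\partial Z,xo)\leq k+1$.
\end{prop}

\subsection{Markings and skeleta}

For each of the finitely many homeomorphism types of domains, fix a model $Y_0$ with a hyperbolic or flat metric and geodesic boundary. The model for $S$ is $S$ itself. Give $\homeo(Y_0)$ a word metric as in the introduction, using half-disks along the boundary. A \emph{marking} of $Y$ is a homeomorphism $x:Y_0\to Y$. The set $M(Y)$ of markings has the metric $d(x,y)=|x^{-1}y|$.

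A path $b$ in $Y$ is \emph{$(x,r)$-short} if a lift of $x^{-1}b$ to the universal cover has diameter less than $r$. A closed curve is $(x,r)$-short if the paths going once around it are. We say \emph{$x$-short} when $r$ is bounded. Arcs of $\partial Y$ are short for every marking.

\head{Militon's theorem} Let $D$ be a compact fundamental domain in $\wt Y_0$. The least number of disk and half-disk generators needed to write $f\in\homeo_0(Y_0)$ is at most an affine function of the diameter of $\wt f(D)$ \cite[Proposition 3.3]{Militon}.

It follows that if every $(x,1)$-short path is $(y,r)$-short, then $d(x,y)\leq C(r)$. Indeed, $y^{-1}x$ then sends generators of $\pi_1Y_0$ to loops of bounded length, so it lies in one of boundedly many mapping classes.

\head{Skeleta} A \emph{skeleton} of $Y$ is a finite connected graph that contains $\partial Y$ and cuts $Y$ into disks. The lifts of these disks are its \emph{tiles}. Up to homeomorphism there are finitely many skeleta with a given number of edges, and we fix a model in $Y_0$ for each. A \emph{marking of a skeleton} $\Theta$ is a marking that takes its model to $\Theta$.

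\begin{lemma}\label{skeleton}
Let $x$ be a marking of a skeleton $\Theta$ with at most $n$ edges.
\begin{enumerate}[label=(\alph*)]
\item A path whose lift meets at most $r$ lifts of non-boundary edges is $(x,C(n,r))$-short.
\item If the non-boundary edges are $(y,r)$-short, then $d(x,y)\leq C(n,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the lift lies in boundedly many closed tiles. In (b), the boundary of each tile has bounded diameter for $y$, and so does the tile, since balls are convex. An $(x,1)$-short path meets boundedly many tiles, so it is $y$-short.
\end{proof}

\subsection{Projections}

An \emph{obstacle} in a domain $Z$ is a finite union $A$ of disjoint arcs and essential closed curves in $Z$. We require that the components meet $\partial Z$ only at endpoints and that at most one of them misses $\partial Z$. A path \emph{respects} $A$ if it is an arc in $A\cup\partial Z$ or its interior misses $A$. A skeleton respects $A$ if its edges do.

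\begin{lemma}\label{gate}
Let $Z$ be a subdomain of $Y$, let $A$ be an obstacle in $Z$, and let $x\in M(Y)$. Then $Z$ has a skeleton with boundedly many edges that respects $A$ and whose edges outside $A\cup\partial Z$ are $x$-short. It may be chosen to contain any one given component of $A$. Let $p_{Z,A}(x)$ be a marking of such a skeleton, and put $p_Z=p_{Z,\emptyset}$.
\begin{enumerate}[label=(\alph*)]
\item Each component of $A$ is short for $p_{Z,A}(x)$. So is each $(x,r)$-short path in $Z$ that respects $A$, with a constant depending on $r$.
\item The map $p_{Z,A}$ is well defined up to bounded error and is coarsely Lipschitz.
\item If $Z'$ is a subdomain of $Z$, then $p_{Z'}(p_Zx)\approx p_{Z'}(x)$.
\end{enumerate}
None of the constants depend on $Y$, $Z$, or $A$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the image under $x$ of a fixed model skeleton, and let $\Theta'=(\Theta\cap Z)\cup A\cup\partial Z$. If a component of $A$ misses $\Theta\cup\partial Z$, join it to the rest of $\Theta'$ by an arc in a face of $\Theta$. Every component of $\partial Z$ meets $\Theta$, so $\Theta'$ is a skeleton of $Z$, although it may have many edges.

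The \emph{pieces} of $\Theta'$ are the components of $A$, the components of $\partial Z$, and the arcs into which these cut the other edges. Consider the graph that records which pieces meet. It is connected. Each piece is within distance 2 of a component of $\partial Z$, of the exceptional component of $A$, or of a piece containing a vertex of $\Theta$. There are boundedly many of these, so the graph has bounded diameter. Hence $H_1(Z;\mathbb Q)$ has a basis of loops that each lie in boundedly many pieces.

Take these pieces, $\partial Z$, the given component of $A$, and boundedly many more pieces to make the union connected. The union is a skeleton. Otherwise its complement would contain a nonseparating closed curve, which has nonzero intersection with some class in $H_1(Z;\mathbb Q)$.

For (a), the deck group acts properly and cocompactly on $\wt Y$. So a lift of an $(x,r)$-short path meets boundedly many lifts of the $x$-short edges. If its interior misses $A$, it meets the edges in $A$ only at its ends. A component of $A$ meets the edges outside $A$ only at vertices of the skeleton. In both cases Lemma~\ref{skeleton}(a) applies.

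If $d(x,x')\leq1$, then by (a) the edges of a skeleton chosen for $x'$ are short for $p_{Z,A}(x)$. So (b) follows from Lemma~\ref{skeleton}(b). Part (c) follows in the same way, using (a) twice.
\end{proof}

We take $p_Y$ to be the identity on $M(Y)$, and we put $d_Z(x,y)=d(p_Zx,p_Zy)$.

\head{Fine graphs of arcs and curves} The vertices of $\cA(Y)$ are the essential proper arcs and the essential nonperipheral closed curves in $Y$. Edges join disjoint vertices. Thus $\cA(S)=\fc$. This graph is connected, because the corresponding graph of isotopy classes is connected and nearby vertices have a common neighbor. Fix a nonseparating vertex $o$ in each model. We put $\pi_Z(x)=p_Z(x)(o)$, and we let $\dd_Z(x,y)$ be the distance from $\pi_Zx$ to $\pi_Zy$.

\begin{lemma}\label{shortvertex}
The map $\pi_Z:M(Y)\to\cA(Z)$ is coarsely Lipschitz. Every $(x,r)$-short vertex of $\cA(Z)$ is within $C(r)$ of $\pi_Z(x)$.
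\end{lemma}

\begin{proof}
By Lemma~\ref{gate} we may take $Z=Y$. Each disk or half-disk of the cover misses some vertex, so the generators move $o$ a bounded distance. Now apply Lemma~\ref{gate} with $A$ equal to the short vertex $\gamma$. The resulting skeleton is $x$-short. So $x$ is a bounded distance from a marking that takes one of finitely many model vertices to $\gamma$.
\end{proof}

\subsection{Proof of the proposition}

We modify a path by homeomorphisms until its first step is controlled. The same idea underlies finiteness results for paths in $\cc$; see \cite{Leasure,BMM}.

\begin{proof}[Proof of Proposition~\ref{descent}]
In an annulus, an essential arc together with the boundary is a skeleton. By Lemma~\ref{skeleton}, disjoint arcs give markings at bounded distance. This proves the first claim.

Suppose that $Y$ is not an annulus, and take a geodesic from $xo$ to $yo$. The two neighbors of a separating vertex lie on the same side of it. We replace that vertex by a nonseparating one on the other side. It now suffices to prove the following by induction on $k$, for all $r$.

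\smallskip
\emph{Let $\gamma_0,\dots,\gamma_k$ be a path of nonseparating vertices, where $\gamma_0$ is $(x,r)$-short and $\gamma_k$ is $(y,r)$-short. Then the inequality holds with $C=C(k,r)$ for the complement of a thin neighborhood of $\partial Y\cup\gamma$, where $\gamma$ is some nonseparating vertex within $k$ of $\gamma_0$.}
\smallskip

Let $Z$ be the complement of a thin open neighborhood of $\partial Y\cup\gamma_0$. Choose an $x$-short graph $\Theta_0$ with boundedly many edges that contains $\partial Y\cup\partial Z$ and cuts this neighborhood into disks. If $\gamma_1$ is an arc, include in $\Theta_0$ its two ends outside $Z$. For $w\in M(Z)$, let $\iota(w)\in M(Y)$ be a marking of the union of $\Theta_0$ with the image under $w$ of a fixed model skeleton. By Lemma~\ref{skeleton}, $w$-short paths are $\iota(w)$-short, the map $\iota$ is coarsely Lipschitz, and $\iota(p_Zx)\approx x$. So $x_1=\iota(p_Zy)$ satisfies
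\begin{equation}\label{firststep}
d(x,x_1)\leq C\,d_Z(x,y)+C.
\end{equation}
If $k=0$, we can choose $\Theta_0$ to be $y$-short as well. Then $x_1\approx y$ and we are done.

Let $k\geq1$. We claim that the path can be changed, keeping its ends, so that $\gamma_1\cap Z$ is short for $p_Zy$. For $k=1$ this is Lemma~\ref{gate}(a). For $k\geq2$ we may assume that $\gamma_2,\dots,\gamma_k$ all meet $\gamma_0$, since otherwise the path can be shortened. For $2\leq j\leq k$, use Lemma~\ref{gate} to choose a skeleton $\Theta_j$ of $Z$ with boundedly many edges that respects $(\gamma_{j-1}\cup\gamma_j)\cap Z$. Let $\Theta_{k+1}$ be a skeleton defining $p_{Z,\gamma_k\cap Z}(y)$. Its non-boundary edges are $y$-short, so its marking is a bounded distance from $p_Zy$.

Both $\Theta_j$ and $\Theta_{j+1}$ respect $\gamma_j\cap Z$. In each component of $Z$ cut along $\gamma_j$, they give two graphs with boundedly many edges in a surface of bounded type. By the change of coordinates principle, there is a homeomorphism $h_j$ of $Z$, fixing $\partial Z\cup(\gamma_j\cap Z)$ pointwise, such that $h_j\Theta_j$ and $\Theta_{j+1}$ meet boundedly many times off that set. Their markings are then at bounded distance.

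For $j=k,\dots,2$ in turn, choose $h_j$, extend it by the identity, and apply it to $\gamma_1,\dots,\gamma_{j-1}$ and $\Theta_2,\dots,\Theta_j$. Since $h_j$ fixes $\gamma_0$ and $\gamma_j$, we still have a path. At the end, the marking of $\Theta_2$ is a bounded distance from $p_Zy$. This proves the claim.

Now $\gamma_1$ is $x_1$-short. By induction, $d(x_1,y)\leq C\,d_{Z'}(x_1,y)+C$ for a suitable $Z'$. Since $p_{Z'}$ is coarsely Lipschitz, \eqref{firststep} gives $d(x,y)\leq C\big(d_Z(x,y)+d_{Z'}(x,y)\big)+C$. One of $Z$ and $Z'$ is the required subdomain.
\end{proof}

\section{Finding large projections}\label{large}

A \emph{$(K,N)$-embedding} of a metric space $W$ is a map $x:W\to G$ such that
$$K^{-1}N|z-z'|-K\leq d(x(z),x(z'))\leq KN|z-z'|+K.$$
Its image need not have bounded diameter in $\fc$, so Proposition~\ref{descent} does not apply directly. The aim of this section is the following substitute.

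\begin{prop}\label{circle}
For every $K$ there is $\epsilon>0$ such that the following holds for all sufficiently large $N$. Let $x$ be a $(K,N)$-embedding of the unit circle, and let $|z-z'|\geq1/K$. Then some proper domain $Z$ satisfies
$$d_Z(x(z),x(z'))\geq\epsilon N\qquad\text{and}\qquad\dd(\partial Z,x(z)o)\leq N/\epsilon.$$
\end{prop}

If there were no such domain, both arcs of the circle would have to pass close to the same markings. The next three lemmas make this precise.

\head{Overlapping domains} Proper domains $Y$ and $Z$ \emph{overlap} if $\partial Z'$ contains an essential arc of $Y$ for every subdomain $Z'$ of $Z$ isotopic to $Z$, and the same holds with $Y$ and $Z$ exchanged. We then fix an essential arc $\rho^Z_Y$ of $Y$ contained in $\partial Z$.

We say that $Y$ and $Z$ \emph{cross} if their boundaries have positive geometric intersection number. Crossing domains overlap. So do domains with $\dd(\partial Y,\partial Z)\geq4$, because a curve at distance at least 3 from $\partial Y$ cuts $Y$ into disks.

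The next lemma is a fine version of Behrstock's inequality \cite{Behrstock}. The proof is modeled on Leininger's, which appears in \cite{Mangahas}.

\begin{lemma}\label{behrstock}
There is $B_0$ such that, if $Y$ and $Z$ overlap and $x\in G$, then $\pi_Yx$ is within $B_0$ of $\rho_Y^Z$ or $\pi_Zx$ is within $B_0$ of $\rho_Z^Y$.
\end{lemma}

\begin{proof}
Fix finitely many curves whose isotopy classes fill $S$. The image of one of them under $x$ contains an essential arc $b$ of $Y$, and $b$ is $x$-short. If $b$ contains an essential arc of $Z$, then that arc is $x$-short and misses $\rho_Z^Y$. Otherwise, we can remove half-disks and slits from $Z$ to find an isotopic subdomain $Z'\subset\inte Z$ that misses $b$. An essential arc of $Y$ in $\partial Z'$ then misses both $b$ and $\rho_Y^Z$. In either case Lemma~\ref{shortvertex} applies.
\end{proof}

\begin{lemma}\label{sum}
There is $C$ such that, if $Z_1,\dots,Z_k$ are proper domains with $\dd(\partial Z_i,\partial Z_j)\geq6$ for $i\neq j$, then
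$$\sum_i d_{Z_i}(x,y)\leq C\,d(x,y)+Ck^2\qquad\text{for all }x,y\in G.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{gate}, there is a marking $w_{ij}$ of $Z_i$ for which all arcs of $\partial Z_j\cap Z_i$ are short. We claim that every $x\in G$ satisfies $p_{Z_i}x\approx w_{ij}$ or $p_{Z_j}x\approx w_{ji}$.

By Proposition~\ref{descent} and induction on complexity, two markings that are far enough apart are far apart in $\cA(Y)$ for some subdomain $Y$. So if the claim fails, there are subdomains $Y$ of $Z_i$ and $Z$ of $Z_j$ for which $\dd_Y(p_{Z_i}x,w_{ij})$ and $\dd_Z(p_{Z_j}x,w_{ji})$ are as large as we like. These domains overlap. An essential arc of $Y$ in $\partial Z_j$ is $w_{ij}$-short and is within 1 of $\rho_Y^Z$. So $\pi_Yw_{ij}\approx\rho_Y^Z$, and likewise $\pi_Zw_{ji}\approx\rho_Z^Y$. This contradicts Lemma~\ref{behrstock}.

Now follow a geodesic from $x$ to $y$ in $G$. By the claim, at each time there is at most one $i$ for which the projection to $M(Z_i)$ is far from all the $w_{ij}$. Suppose this happens $t_i$ times for the index $i$. At the other times, the projection lies in one of $k-1$ balls of bounded radius. So $d_{Z_i}(x,y)\leq C(t_i+k)$, and we sum over $i$.
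\end{proof}

\head{Bicorns} A \emph{bicorn} of transverse curves $\alpha$ and $\beta$ is $\alpha$, $\beta$, or a simple closed curve made of one arc of each. For nonseparating curves on a punctured surface of genus $g$, Rasmussen showed that geodesics in the nonseparating curve graph are uniformly Hausdorff close to the set of nonseparating bicorns. The bound does not depend on the number of punctures; see \cite{Ras1} and \cite[Section 2]{Ras2}.

It follows that each vertex of a geodesic in $\fc$ between nonseparating curves is a bounded distance from a nonseparating bicorn. Indeed, by hyperbolicity we may use a geodesic of nonseparating curves. Puncture every complementary region of their union. For curves in minimal position relative to the punctures, $\dd$ equals the distance in the graph of isotopy classes of curves on the punctured surface that remain essential in $S$ \cite[Lemma 3.4]{BHW}. So our path is a geodesic in Rasmussen's graph, and his bound transfers to $\dd$.

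The next proof uses combing along an arc, as in \cite{Hatcher,DP}.

\begin{lemma}\label{between}
There is $C_0$ with the following property. Let $x,y\in G$, and let $m$ be a vertex of a geodesic from $xo$ to $yo$. Then some $w\in G$ satisfies $\dd(wo,m)\leq C_0$ and
$$d_Z(x,w)\leq C_0\,d_Z(x,y)+C_0\qquad\text{for every domain $Z$, including $Z=S$.}$$
\end{lemma}

\begin{proof}
Choose a nonseparating bicorn of $xo$ and $yo$ near $m$. If it is $xo$ or $yo$, take $w=x$ or $w=y$. Otherwise write it as $a\cup b$, with $a\subset xo$ and $b\subset yo$, and put $w=p_{S,a}(y)$. Both arcs are $w$-short by Lemma~\ref{gate}(a), so $wo\approx m$.

Given $Z$, let $A=a\cap Z$. The edges of a skeleton defining $p_{Z,A}(y)$ are short for both $p_Zw$ and $p_{Z,A}(p_Zy)$. Hence $p_Zw\approx p_{Z,A}(p_Zy)$. Since $a$ is $x$-short, we also have $p_Zx\approx p_{Z,A}(p_Zx)$. The inequality follows because $p_{Z,A}:M(Z)\to M(Z)$ is coarsely Lipschitz.
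\end{proof}

\begin{proof}[Proof of Proposition~\ref{circle}]
We choose a large integer $n$ depending on $K$, then a small $\epsilon$, and then a large $N$. Divide each of the two arcs from $z$ to $z'$ into $n$ equal parts. This gives sequences $x_0,\dots,x_n$ and $y_0,\dots,y_n$ in $G$, with $x_0=y_0=x(z)$ and $x_n=y_n=x(z')$. Their steps have length at most $s=8KN/n$.

Let $\ell$ be a geodesic from $x_0o$ to $x_no$. For each vertex $m$ of $\ell$, let $w(m)$ be given by Lemma~\ref{between}, using $x_0$ and $x_n$ at the two ends. Suppose that the proposition fails. Since $\ell$ has length at most $C(K)N$, every proper domain $Z$ whose boundary is within $N$ of $\ell$ satisfies
\begin{equation}\label{smallproj}
d_Z(x_0,w(m))\leq C_0\epsilon N+C_0\leq s\qquad\text{for all }m.
\end{equation}

Let $\delta$ be a hyperbolicity constant for $\fc$, and put $R=3C_0+2\delta+2$. Call $m$ \emph{good} if
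\begin{enumerate}[label=(\roman*)]
\item for some $i$ and $j$, it is within $2\delta$ of geodesics $[x_io,x_{i+1}o]$ and $[y_jo,y_{j+1}o]$, and
\item $d_Z(x_0,x_i)\leq s$ and $d_Z(x_0,y_i)\leq s$ for all $i$ and all proper $Z$ with $\dd(\partial Z,m)\leq R$.
\end{enumerate}
By thinness of quadrilaterals, (i) can fail only within $4\delta$ of the closest-point projection to $\ell$ of some $x_io$ or $y_jo$. Suppose that (ii) fails for the same point $x_i$ or $y_i$ at $k$ vertices that are pairwise more than $2R+8$ apart. Then Lemma~\ref{sum} gives $ks\leq Cns+Ck^2$. For $k=\lceil2Cn\rceil$ and $N$ large, this is impossible. So all but at most $L$ vertices are good, where $L$ depends only on $n$.

Let $m$ be good, with $i$ and $j$ as in (i). Lemma~\ref{between} for $x_i$ and $x_{i+1}$ gives $w'$ with $d(x_i,w')\leq2C_0s$ and $\dd(w'o,m)\leq C_0+2\delta+1$. By \eqref{smallproj} and (ii), we have $d_Z(w(m),w')\leq Cs$ for every proper $Z$ with $\dd(\partial Z,m)\leq R$. Proposition~\ref{descent} now gives
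$$d(w(m),x_i)\leq C_1s,$$
where $C_1$ depends only on $S$. In the same way, $d(w(m),y_j)\leq C_1s$.

Thus $x_i$ and $y_j$ come from points of the circle at distance at most $C(K)/n$. These points lie on different arcs, so they are within $C(K)/n$ of $z$ or of $z'$. If $n$ is large enough, then $w(m)$ is within $d(x_0,x_n)/4$ of $x_0$ or of $x_n$.

Hence there are vertices $m$ and $m'$, each good or an end of $\ell$, with $\dd(m,m')\leq L+1$ and
$$d(w(m),w(m'))\geq d(x_0,x_n)/2\geq N/(4K^2).$$
But Proposition~\ref{descent} and \eqref{smallproj} bound this distance by $C(L)(\epsilon N+1)$. For small $\epsilon$ and large $N$, this is a contradiction.
\end{proof}

\section{Recognizing isotopy classes}\label{fibers}

This section carries out Step 2 of the outline.

\begin{prop}\label{cosets}
For every $K$ there is $C$ such that, if $\Phi$ is a $K$-quasi-isometry of $G$ and $[x]=[y]$, then $[\Phi x]$ and $[\Phi y]$ are within $C$ in $\Gamma$.
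\end{prop}

\subsection{A homology class that cannot be moved}

Put $n=2g-2$. Harer \cite{Harer} proved that $\cc$ is homotopy equivalent to a wedge of $n$-spheres, and the wedge is nontrivial \cite{Harer,IJ}. By the Hurewicz theorem there is a simplicial map $\kappa:S^n\to\cc$, for some triangulation of the sphere, whose class $\theta_0\in H_n(\cc)$ is nonzero. The next lemma uses the filtration from Harer's proof.

\begin{lemma}\label{pinned}
There is a multicurve $\sigma$ such that every subcomplex of $\cc$ carrying $\theta_0$ contains a curve of $\sigma$.
\end{lemma}

\begin{proof}
Let $X_k$ be the full subcomplex of the barycentric subdivision spanned by the multicurves with at least $k$ components. Then
$$H_j(X_k,X_{k+1})=\bigoplus_{|\sigma|=k}\wt H_{j-1}(\operatorname{link}\sigma).$$
The link of $\sigma$ is the join of the curve complexes of its complementary components. By \cite{Harer}, the complex of such a component $R$ is homotopy equivalent to a wedge of spheres of dimension at most $-\chi(R)-1$. So the link has no homology above degree $n-1$, and $H_n(X_{k+1})\to H_n(X_k)$ is injective.

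Let $k$ be the largest index with $\theta_0\in H_n(X_k)$. The image of $\theta_0$ in $H_n(X_k,X_{k+1})$ has a nonzero coordinate, and we let $\sigma$ be its index.

Suppose that $\theta_0$ is carried by a subcomplex with vertex set $V$. Let $X^V_j\subset X_j$ be spanned by the multicurves that contain a curve of $V$. Then $H_n(X_j^V,X_{j+1}^V)$ is the summand of $H_n(X_j,X_{j+1})$ indexed by these multicurves. By induction, $\theta_0$ comes from $H_n(X_j^V)$ for every $j\leq k$. The case $j=k$ shows that $\sigma$ contains a curve of $V$.
\end{proof}

\subsection{Sheets and adapted families}

Let $W=S^n\times S^2$ be the product of unit spheres. A \emph{sheet} is a $(K,N)$-embedding of $W$. Two sheets $x$ and $x'$ are \emph{close} if $d(x(z),x'(z))\leq K$ for all $z$.

\head{The standard sheet} Realize the curves $a$ in the image of $\kappa$ by geodesics. Let $t_a(z)$ be the barycentric coordinate at $a$ of the image under $\kappa$ of the first coordinate of $z$. We may take these functions to be Lipschitz. Choose a bi-Lipschitz embedding $(e_1,\dots,e_J):W\to[1,2]^J$. In a thin collar of each $a$, choose disjoint essential annuli $Q_{a,1},\dots,Q_{a,J}$, with Dehn twists $T_{a,j}$. We take the collars so thin that $Q_{a,j}$ has an essential arc $b_{a,j}$ missing all the other annuli. Define
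$$x_N(z)=\prod_{a,j}T_{a,j}^{\,k_{a,j}(z)},\qquad k_{a,j}(z)=\lfloor Nt_a(z)e_j(z)\rfloor.$$
Over each closed simplex of $S^n$, the twists that occur commute. So $x_N$ is well defined and satisfies the upper bound for a sheet. The image of $b_{a,j}$ under $x_N(z)$ is short for $x_N(z)$, and so
\begin{equation}\label{twist}
\pi_{Q_{a,j}}(x_N(z))\approx T_{a,j}^{\,k_{a,j}(z)}(b_{a,j}).
\end{equation}
The arcs $T_{a,j}^k(b_{a,j})$ and $T_{a,j}^{k'}(b_{a,j})$ are at distance at least $|k-k'|-2$. Since $\sum_at_ae_j=e_j$, for each pair $z,z'$ one of the annuli $Q$ satisfies
\begin{equation}\label{twistlower}
\dd_Q(x_N(z),x_N(z'))\geq N|z-z'|/C-C.
\end{equation}
Thus $x_N$ is a sheet, with a constant $K$ that does not depend on $N$.

\head{Constants} Fix any $K$ at least this large. Choose $L$ so that $\dd_Y(x(z),x'(z'))\leq L$ for every domain $Y$, whenever $x$ and $x'$ are close sheets and $|z-z'|\leq2/N$. By \eqref{twist} there is $B_1$ such that, when $t_a(z)=0$, the vertex $\pi_{Q_{a,j}}(x_N(z))$ is within $B_1$ of $\rho^Q_{Q_{a,j}}$ for each of our annuli $Q$ crossing $Q_{a,j}$. Put $B=B_0+B_1+L$. These constants do not depend on $N$.

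\head{Adapted families} Suppose that numbers $m_2,\dots,m_{3g-1}$ are given. Put
$$M_\ell=m_\ell+\dots+m_{3g-1},\qquad D_\ell=2M_\ell(2B+2+L).$$
A family $\cY=\cY_2\cup\dots\cup\cY_{3g-1}$ of proper domains is \emph{adapted} to a sheet $x$ if
\begin{enumerate}[label=(\roman*)]
\item $\cY_\ell$ has at most $m_\ell$ members, each of complexity at most $\ell$,
\item each member of $\cY_{\ell-1}$ is a subdomain of a member of $\cY_\ell$, and
\item whenever $|z-z'|\geq1$, some $Y\in\cY$ satisfies $\dd_Y(x(z),x(z'))>D_{\xi(Y)}$.
\end{enumerate}

\begin{lemma}\label{adapted}
There are $m_\ell$, $N$, and $C$, depending only on $K$, such that every sheet $x$ has an adapted family whose boundary curves are within $C$ of $x(z)o$ for all $z$. Moreover, the annuli $Q_{a,j}$ form an adapted family for $x_N$.
\end{lemma}

\begin{proof}
Call $(z,z')$ a \emph{distant pair} if $|z-z'|\geq1$. We use the following observation. Suppose that each pair in some set has a domain $Z$ with $d_Z(x(z),x(z'))\geq2\epsilon N$. For large $N$, the same domain gives at least $\epsilon N$ for all pairs within $\epsilon/C(K)$ of $(z,z')$. By compactness of $W\times W$, at most $C(K,\epsilon)$ of these domains suffice to give $\epsilon N$ for the whole set.

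We choose $\epsilon_\ell$, $m_\ell$, and $\cY_\ell$ by downward induction. We require that each distant pair either satisfies (iii) for a domain already chosen, or has $d_Y(x(z),x(z'))\geq\epsilon_\ell N$ for some $Y\in\cY_\ell$. Every distant pair lies on a uniformly bi-Lipschitz circle in $W$. So Proposition~\ref{circle} and the observation give $\cY_{3g-1}$.

Suppose that $\cY_\ell$ has been chosen, with $\ell>2$. Then $D_\ell$ is determined. Put the members of complexity less than $\ell$ into $\cY_{\ell-1}$. Next consider a member $Y$ of complexity $\ell$, and a distant pair with $d_Y\geq\epsilon_\ell N$ and $\dd_Y\leq D_\ell$. For large $N$, Proposition~\ref{descent} gives a subdomain $Z$ of smaller complexity with $d_Z\geq2\epsilon_{\ell-1}N$. Here $\epsilon_{\ell-1}\leq\epsilon_\ell$ depends only on $\epsilon_\ell$ and $D_\ell$. By the observation we need only add boundedly many such $Z$ to $\cY_{\ell-1}$.

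At $\ell=2$, all the domains are annuli. For large $N$, the inequality $d_Y\geq\epsilon_2N$ then implies $\dd_Y>D_2$. This proves (iii).

At each stage we take $m_\ell$ to be at least the number of annuli $Q_{a,j}$. Taking every $\cY_\ell$ to be this set of annuli gives an adapted family for $x_N$ when $N$ is large, by \eqref{twistlower}. We now fix $N$. The bound $C$ comes from Proposition~\ref{circle}, since every member of the family lies in a member of $\cY_{3g-1}$.
\end{proof}

From now on, all sheets have this value of $N$.

\begin{lemma}\label{clusters}
Let $\cY$ be an adapted family and let $Y$ be any proper domain of complexity $\ell$. The arcs $\rho^Z_Y$, for $Z\in\cY$ crossing $Y$, lie in $M_\ell$ balls of radius 1 in $\cA(Y)$.
\end{lemma}

\begin{proof}
Use one ball for each member of $\cY_{\ell'}$ with $\ell'>\ell$. Every other $Z$ is a subdomain of some $Z^+\in\cY_\ell$. It suffices to show that if $Z$ crosses $Y$, then $\partial Z^+$ contains a vertex of $\cA(Y)$, since any such vertex is within 1 of $\rho_Y^Z$.

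If there is no such vertex, then $Y$ can be isotoped off $\partial Z^+$. Since $Z$ crosses $Y$, it is isotoped into $Z^+$. But $\xi(Z^+)\leq\xi(Y)$, so $Y$ is isotopic to $Z^+$. Then $Z$ does not cross $Y$, a contradiction.
\end{proof}

\subsection{The homology class of a sheet}

Call an open set $U\subset W$ \emph{large} if every component of $W\setminus U$ has diameter less than 1.

\begin{lemma}\label{fundamental}
Each large set has a class $[U]\in H_n(U)$ such that $[W]=[S^n\times\mathrm{pt}]$ and inclusions of large sets preserve these classes.
\end{lemma}

\begin{proof}
By compactness, $W\setminus U$ is a finite disjoint union of compact sets $E_i$ of diameter less than 1. Consider the spheres $S^n\times\{w\}$, where $w$ is antipodal to the second coordinate of a point of $E_i$. They all represent the same class $c_i\in H_n(W\setminus E_i)$, and $c_i$ maps to $[W]$. Since $n$ is even, $H_{n+1}(W)=0$. The Mayer--Vietoris sequence and induction therefore give a unique class in $H_n(U)$ that maps to every $c_i$. This property persists when the $E_i$ are shrunk or subdivided. So the class is independent of the partition and is preserved by inclusions.
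\end{proof}

Let $\cY$ be adapted to $x$. For $Y\in\cY$, let $U_Y$ be the open $1/N$-neighborhood of
$$\{z\in W:\ \pi_Y(x(z))\text{ is more than $B$ from $\rho_Y^Z$, for every $Z\in\cY$ crossing $Y$}\}.$$
If $Y$ and $Z$ cross, then $U_Y\cap U_Z=\emptyset$, by Lemma~\ref{behrstock} and the inequality $B\geq B_0+L$. Label each $U_Y$ by the isotopy class of one boundary curve of $Y$. Sets with a common point have labels that span a simplex. So a partition of unity on $U=\bigcup U_Y$ gives a map $\nu:U\to\cc$. We will see that $U$ is large, and we define
$$\theta(x,\cY)=\nu_*[U]\in H_n(\cc).$$

\begin{lemma}\label{invariance}
The set $U$ is large. If $x$ and $x'$ are close sheets with adapted families $\cY$ and $\cY'$, then $\theta(x,\cY)=\theta(x',\cY')$. For the standard sheet, this class is $\theta_0$.
\end{lemma}

\begin{proof}
For $Y\in\cY$, define $V_Y\subset U_Y$ as above, but let $Z$ range over $\cY\cup\cY'$. Put $V=\bigcup V_Y$. Define $V'_Y$ and $V'$ in the same way from $x'$ and $Y\in\cY'$.

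Let $z$ and $z'$ lie in one component of $W\setminus V$, and let $Y\in\cY$ have complexity $\ell$. Join $z$ to $z'$ in that component by a sequence with steps at most $1/N$. Its image in $\cA(Y)$ has steps at most $L$. By Lemma~\ref{clusters}, it lies in $2M_\ell$ balls of radius $B+1$. So $\dd_Y(x(z),x(z'))\leq D_\ell$. This holds for every $Y\in\cY$, and so $|z-z'|<1$. Thus $V$ and $U$ are large, and so is $V'$.

Because the sheets are close, $V_Y$ and $V'_Z$ are disjoint when $Y$ and $Z$ cross. So the combined cover gives a map $\hat\nu:V\cup V'\to\cc$. On $V$, both $\nu$ and $\hat\nu$ are linearly homotopic to the map given by the sets $V_Y$. By Lemma~\ref{fundamental},
$$\theta(x,\cY)=\hat\nu_*[V]=\hat\nu_*[V\cup V']=\hat\nu_*[V']=\theta(x',\cY').$$

Finally, take $x_N$ with the family of annuli. Each annulus crosses another, since otherwise $\kappa$ would land in a cone. By the choice of $B$, we have $t_a>0$ on $U_{Q_{a,j}}$. So $\nu$ is linearly homotopic to $\kappa$ composed with the projection to $S^n$, and $\nu_*[U]=\theta_0$.
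\end{proof}

\subsection{Proof of the proposition}

\begin{proof}[Proof of Proposition~\ref{cosets}]
Let $\Psi$ be a quasi-inverse of $\Phi$. Given $f\in G_0$, choose a path $f_t$ from the identity to $f$, and put $q_t(y)=\Phi(f_t\Psi(y))$. For any $y\in G$, the maps
$$z\longmapsto y^{-1}q_t(y\,x_N(z))$$
are sheets, after enlarging $K$ independently of $N$, $f$, $t$, and $y$. Fix $N$ by Lemma~\ref{adapted}.

The sheet for $t=0$ is close to $x_N$. The set $\Psi(y\,x_N(W))$ is finite, and a small neighborhood of the identity in $G$ is bounded. So the sheets for $t$ and $t'$ are close when $|t-t'|$ is small enough. By Lemma~\ref{invariance}, the sheet for $t=1$ has class $\theta_0$. By Lemma~\ref{pinned}, one of its labels is a curve of $\sigma$. By Lemma~\ref{adapted}, the mapping class
$$\gamma_y=[y^{-1}q_1(y)]$$
therefore moves $[o]$ at most $C_2$ in $\cc$, where $C_2$ depends only on $K$.

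We now use the weak proper discontinuity of pseudo-Anosov classes \cite{BF}. It gives $h\in G$ such that only finitely many mapping classes move both $[o]$ and $[ho]$ at most $2C_2$. Write $q_1(yh)=q_1(y)k$, so that $[k]$ lies in a finite set depending only on $K$. Since $\gamma_{yh}=[h]^{-1}\gamma_y[k]$, the class $\gamma_y$ sends $[o]$ within $C_2$ of $[o]$ and sends $[ko]$ within $C_2$ of $[ho]$. For each $[k]$, only finitely many classes do this. Hence $\gamma_y$ has bounded length. Taking $y=\Phi(x)$ gives $[\Phi(fx)]\approx[\Phi(x)]$.
\end{proof}

\section{Constructing a homeomorphism}\label{points}

Fix an essential separating curve $c$, with sides $Y_1$ and $Y_2$. This section carries out Step 3 by proving the following.

\begin{prop}\label{homeo}
For every $K$ there is $C$ with the following property. Let $\Phi$ be a $K$-quasi-isometry of $G$ with $[\Phi x]=[x]$ for all $x$. Then there is $F\in G$ such that $\dd(\Phi(f)c,Ffc)\leq C$ for all $f\in G_0$.
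\end{prop}

An \emph{$i$-block} is a component of the preimage of $Y_i$ in $\wt S$. The blocks are the vertices of a tree, whose edges are the lifts of $c$. Fix a lift $\wt c$, with adjacent blocks $\wt Y_1$ and $\wt Y_2$. Their stabilizers $\Lambda_1$ and $\Lambda_2$ generate the deck group $\Lambda$.

Each $f\in G_0$ has a unique lift that commutes with $\Lambda$, and we also call it $f$. Let $\cP=G_0c$ be the set of curves isotopic to $c$. For $\gamma=fc$, the sets $Y_i(\gamma)=fY_i$, $\wt\gamma=f\wt c$, and $\wt Y_i(\gamma)=f\wt Y_i$ depend only on $\gamma$. We write $\gamma\ll\delta$ if $Y_1(\gamma)\cap Y_2(\delta)=\emptyset$. Every statement below has a counterpart with the indices 1 and 2 exchanged.

\subsection{Two pseudo-Anosov maps}

Collapse $\partial Y_i$ to a point $*$. On the resulting closed surface, choose an Anosov or pseudo-Anosov map for which $*$ is a regular fixed point, with local form $(s,t)\mapsto(\lambda_is,t/\lambda_i)$ and $\lambda_i>1$. In the coordinates $\operatorname{sgn}(s)/\log(1/|s|)$ and $\operatorname{sgn}(t)/\log(1/|t|)$, this map is tangent to the identity. Blowing up $*$ in these coordinates therefore gives a homeomorphism of $Y_i$ that fixes $c$ pointwise. We extend it by the identity to $\phi_i\in G$, and we use the lift that fixes $\wt c$ pointwise. The maps $\phi_1$ and $\phi_2$ commute.

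The interior of $Y_i$ carries a singular flat metric and two measured foliations. Minimizing transverse measure over paths gives continuous pseudometrics $\mu_i^+$ and $\mu_i^-$ on $\wt S$. They vanish on each block of the other type, and they are preserved by $\Lambda$ and by the other map. We choose the signs so that
$$\mu_i^\pm(\phi_i^{-1}p,\phi_i^{-1}q)=\lambda_i^{\pm1}\mu_i^\pm(p,q).$$
Write $\mu^\pm$, $\phi$, and $\lambda$ for the objects with index 1.

\begin{lemma}\label{flat}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For $\mu^++\mu^-$, distinct 2-blocks are at least some $\epsilon_0\in(0,1)$ apart, and each interior point of a 1-block is at positive distance from the union of the 2-blocks.
\item If a 2-block $b$ separates $p$ from $q$, then $\mu^\pm(p,q)=\mu^\pm(p,b)+\mu^\pm(b,q)$.
\item Let $R$ be a closed set in a finite neighborhood of a 2-block $b$. If $\mu^\pm(\cdot,b)\leq r$ on $\partial R$, then the same holds on $R$.
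\item If $d(p,q)\leq r$ and $m\geq0$, then $d(\phi^{\mp m}p,\phi^{\mp m}q)\leq C\lambda^m\mu^\pm(p,q)+C(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Collapsing the 2-blocks gives a nonpositively curved flat space. Its geodesics minimize both transverse measures, so $\mu^++\mu^-$ is at least the flat distance. This gives (a), and (b) is immediate.

For (c), each point outside $b$ lies in a connected set of $\mu^+$-diameter zero that leaves every finite neighborhood of $b$. This set is either another 2-block or an infinite ray in a leaf, along which $\mu^-(\cdot,b)$ tends to infinity. If the point is in $R$, the set meets $\partial R$. The other sign is symmetric.

For (d), the flat geodesic from $p$ to $q$ consists of at most $C(r)$ straight segments. A straight segment of length $l$ has bounded winding each time it passes $*$, so it has diameter at most $Cl+C$ in $\wt S$. In $\wt S$ the segments are joined by paths in distinct 2-blocks. These paths can be chosen of diameter at most $C(r)$, since distinct 2-blocks have bounded closest-point projections to one another. The map $\phi^{\mp m}$ acts on each 2-block as a deck transformation. It takes the straight segments to straight segments of total length at most $\lambda^m\mu^\pm(p,q)+C(r)$.
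\end{proof}

\begin{lemma}\label{push}
Let $\gamma\in\cP$, and suppose that $\mu^\pm(\cdot,\wt Y_2)\leq r$ on $\wt\gamma$ for both signs. Then $\dd(\gamma,c)\leq C(r)$. Moreover, some $k\in G_0$ satisfies $kc=\gamma$ and $\mu^\pm(kp,p)\leq C(r)$ for all $p$.
\end{lemma}

\begin{proof}
After a small isotopy, $\gamma$ is transverse to $c$. By Lemma~\ref{flat}(a) and (b), the blocks met by $\wt\gamma$ lie within $C(r)$ of the edge $\wt c$ in the tree.

The inessential arcs of $\gamma\cap Y_i$ cut off half-disks, and the maximal ones are disjoint. A \emph{round} pushes all of these across $c$, by an isotopy supported in small disjoint neighborhoods of them. A lifted half-disk is bounded by an arc in a translate of $\wt\gamma$ and an arc in a 2-block. By Lemma~\ref{flat}(c), its $\mu^\pm$-diameter is at most $2r$. So a round moves points at most $2r+1$, and the new curve satisfies the hypothesis with $3r+1$ in place of $r$. A round fixes a curve on the other side of $c$, so it changes $\dd(\gamma,c)$ by at most 2.

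A round does not move $\wt\gamma$ into a new block. An arc of $\wt\gamma$ in a farthest block enters and leaves through the same lift of $c$, so it is inessential. Thus two rounds, one on each side, remove all the farthest blocks. After $C(r)$ rounds, $\gamma$ is disjoint from $c$. The strip between $\wt\gamma$ and $\wt c$ then has bounded $\mu^\pm$-diameter, by Lemma~\ref{flat}(c). We finish with an isotopy across the annulus between $\gamma$ and $c$, and we let $k$ be the inverse of the composition of these moves.
\end{proof}

\subsection{Passing to the limit}

Let $T_i^\pm$ be the completion of the metric quotient of $(\wt S,\mu_i^\pm)$, and let $\tau_i^\pm:\wt S\to T_i^\pm$ be the natural map. Each 2-block becomes a point of $T_1^\pm$, and each 1-block becomes a point of $T_2^\pm$. For $f\in G_0$, put
$$u^\pm(f)=\tau_1^\pm\circ f^{-1},\qquad v^\pm(f)=\tau_2^\pm\circ f^{-1}.$$
Let $\cM_1^\pm$ and $\cM_2^\pm$ be the closures of these sets of maps in the supremum metric $d_\infty$. Their elements are continuous and $\Lambda$-equivariant. Put $\cM_i=\cM_i^+\times\cM_i^-$.

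For $u\in\cM_1$ and $v\in\cM_2$, we write $u\perp v$ if, for each of the four choices of signs $s$ and $t$, the pair $(u^s,v^t)$ is a limit of pairs $(u^s(f),v^t(f))$. We call $u$ \emph{balanced} if there are $r$ and elements $f_m\in G_0$, for $m\in\mathbb Z$, such that
$$d_\infty(u^\pm,u^\pm(f_m))\leq r\lambda^{\mp m}\quad\text{for both signs.}$$
Balanced elements of $\cM_2$ are defined in the same way. Each $u(f)$ and $v(f)$ is balanced.

Let $\Phi$ be as in Proposition~\ref{homeo}. It has a quasi-inverse $\Psi$ that also preserves each coset.

\begin{lemma}\label{limit}
The map $\Phi$ induces bi-Lipschitz bijections $\Phi_*$ of the four spaces $\cM_i^\pm$, with inverses $\Psi_*$. They preserve $\perp$. For $f\in G_0$, the elements $\Phi_*u(f)$ and $\Phi_*v(f)$ are balanced, and $d_\infty(\Phi_*u^\pm(f),u^\pm(\Phi f))\leq C(K)$.
\end{lemma}

\begin{proof}
Write $\phi^{m,n}=\phi_1^m\phi_2^n$. An element of $G_0$ with bounded length in $G$ moves the points of $\wt S$ a bounded distance, since its lift is a uniform quasi-isometry that commutes with $\Lambda$. So for $f,h\in G_0$,
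\begin{equation}\label{contract}
f\phi^{m,n}\approx h\phi^{m,n}\quad\Longrightarrow\quad d_\infty(u^\pm(f),u^\pm(h))\leq C\lambda_1^{\mp m}.
\end{equation}

Define $\Phi_{m,n}:G_0\to G_0$ by $\Phi(f\phi^{m,n})=\Phi_{m,n}(f)\phi^{m,n}$. By \eqref{contract}, changing $m$ or $n$ by 1 changes $u^\pm(\Phi_{m,n}f)$ by at most $C\lambda_1^{\mp m}$. So these maps converge as $m\to\pm\infty$, to a limit $U^\pm(f)$ that does not depend on $n$. In the same way we obtain $V^\pm(f)$. Summing geometric series, we have for all $m$ and $n$
\begin{equation}\label{rate}
d_\infty\big(U^\pm(f),u^\pm(\Phi_{m,n}f)\big)\leq C\lambda_1^{\mp m},\qquad
d_\infty\big(V^\pm(f),v^\pm(\Phi_{m,n}f)\big)\leq C\lambda_2^{\mp n}.
\end{equation}

Let $e=d_\infty(u^+(f),u^+(h))$ and $m\geq0$. By Lemma~\ref{flat}(d), the map $\phi^{-m}f^{-1}h\phi^m$ moves points at most $C\lambda^me+C(f,h)$. By Militon's theorem, $f\phi^m$ and $h\phi^m$ are joined in the coset $G_0\phi^m$ by a path of length at most $C\lambda^me+C(f,h)$. Apply $\Phi$ to this path, and use \eqref{contract} at each step. Letting $m\to\infty$, we find that $d_\infty(U^+(f),U^+(h))\leq Ce$. So $u^+(f)\mapsto U^+(f)$ extends to a Lipschitz map $\Phi_*$ of $\cM_1^+$. The other three spaces are treated in the same way.

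By \eqref{rate}, the map $\Psi_*\Phi_*u^+(f)$ is the limit of $u^+(\Psi_{m,0}\Phi_{m,0}f)$. By \eqref{contract}, this limit is $u^+(f)$. So $\Psi_*$ and $\Phi_*$ are mutually inverse. Sending both $m$ and $n$ to infinity in \eqref{rate}, with each choice of signs, gives $\Phi_*u(f)\perp\Phi_*v(f)$. By continuity, $\perp$ is preserved. The last claims are special cases of \eqref{rate}.
\end{proof}

\subsection{Detecting disjointness}

For $u\in\cM_1$, define
$$|u|(p)=\inf_{b}\big(d(u^+(p),b)+d(u^-(p),b)\big),$$
where $b$ ranges over the 2-blocks. This descends to a continuous function on $S$, and it depends continuously on $u$ in the supremum norm. Define $|v|$ for $v\in\cM_2$ using 1-blocks. By Lemma~\ref{flat}(a), the function $|u(f)|$ is positive exactly on $\inte fY_1$, and $|v(f)|$ is positive exactly on $\inte fY_2$. We take $\epsilon_0$ small enough for both indices.

Where $|u|<\epsilon_0/2$, the nearest 2-block is unique and locally constant. If $|u|\leq\epsilon<\epsilon_0/2$ on a curve $\gamma\in\cP$, then the nearest block along $\wt\gamma$ is preserved by the stabilizer of $\wt c$. So it is $\wt Y_2$, and
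\begin{equation}\label{oncurve}
d(u^\pm(\cdot),\wt Y_2)\leq\epsilon\quad\text{on }\wt\gamma.
\end{equation}

\begin{lemma}\label{necessary}
If $u\perp v$, then at every point $|u|=0$ or $|v|=0$. Moreover, for each $\epsilon>0$ there is $\zeta\in\cP$ on which $|u|<\epsilon$ and $|v|<\epsilon$.
\end{lemma}

\begin{proof}
Let $e$ be a lift of $c$, adjacent to the 1-block $a$ and the 2-block $b$. By Lemma~\ref{flat}(b), the two sides of $e$ divide $T_1^\pm\setminus\{b\}$ into two open sets. They divide $T_2^\pm\setminus\{a\}$ in the same way. The points $u^s(f)(p)$ and $v^t(f)(p)$ never lie on opposite sides of $e$. This condition is closed, so it also holds for $u^s(p)$ and $v^t(p)$.

Suppose that $|u|(p)$ and $|v|(p)$ are both positive. Then for every $e$, at least one of $u^\pm(p)$ lies on a definite side, and so does at least one of $v^\pm(p)$. So all the definite sides agree, and we orient the edge $e$ of the tree toward this side. Following these orientations, we reach a sink or we travel along a ray. If the sink is a 2-block $b$, then neither of $u^\pm(p)$ lies beyond a boundary line of $b$. So both equal $b$, and $|u|(p)=0$. A sink at a 1-block gives $|v|(p)=0$. A ray gives infinitely many successive 2-blocks between its start and both points $u^\pm(p)$. By Lemma~\ref{flat}(a) and (b), one of these points is then infinitely far away. Each case is a contradiction.

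For the second claim, let $\epsilon<\epsilon_0/2$. Approximate $|u|-|v|$ to within less than $\epsilon$ by a smooth function with regular value 0. Its zero set cuts $S$ into pieces, on each of which $|u|<\epsilon$ or $|v|<\epsilon$. Both inequalities hold on the zero set. The fundamental group of each piece preserves a block. Since $\Lambda$ preserves none, some component $\zeta$ of the zero set is essential. Its fundamental group preserves a block of each type, and hence an edge of the tree. So $\zeta$ is isotopic to $c$.
\end{proof}

\begin{lemma}\label{sufficient}
Let $\gamma\in\cP$.
\begin{enumerate}[label=(\alph*)]
\item Let $u$ be balanced with constant $r$, and suppose that $|u|\leq\epsilon$ on $\gamma$, where $0<\epsilon<\epsilon_0/2$. For each sign there is $f\in G_0$ with $fc=\gamma$ and $d_\infty(u^\pm,u^\pm(f))\leq C(r)\epsilon$.
\item If $f,h\in G_0$ and $fc=hc$, then $u(f)\perp v(h)$.
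\item If $u$ and $v$ are balanced and $|u|=|v|=0$ on $\gamma$, then $u\perp v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider the sign $+$. Choose $m\geq0$ with $\lambda^{-m}\leq\epsilon<\lambda^{1-m}$. Let $f_m$ be as in the definition of balanced, and put $\gamma'=\phi^{-m}f_m^{-1}\gamma$. By \eqref{oncurve}, on $\wt\gamma'$ we have
$$\mu^+(\cdot,\wt Y_2)\leq\lambda^m(\epsilon+r\lambda^{-m}),\qquad\mu^-(\cdot,\wt Y_2)\leq\lambda^{-m}(\epsilon+r\lambda^m).$$
Both bounds are at most $\lambda+r$. Let $k$ be given by Lemma~\ref{push} for $\gamma'$, and put $f=f_m\phi^mk\phi^{-m}$. Then $fc=\gamma$ and $d_\infty(u^+(f),u^+(f_m))\leq C(r)\lambda^{-m}$. The other sign is symmetric.

For (b), the map $k=f^{-1}h$ preserves $Y_2$, and its lift commutes with $\Lambda_2$. So its restriction to $Y_2$ is isotopic to the identity. Spreading this isotopy over a thin collar gives $k'\in G_0$ that agrees with $k$ on the 2-blocks and is supported near $Y_2$. Then $v(fk')=v(h)$, and $u(fk')\to u(f)$ as the collar shrinks.

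Part (c) follows from (a) and (b) by letting $\epsilon\to0$.
\end{proof}

\head{An order on two copies of $\cP$} Let $\cP'$ be a second copy of $\cP$. For each curve $\alpha$ choose $f_\alpha\in G_0$ with $f_\alpha c=\alpha$. Put
$$(u_\alpha,v_\alpha)=\begin{cases}(\Phi_*u(f_\alpha),\Phi_*v(f_\alpha))&\text{if }\alpha\in\cP,\\(u(f_\alpha),v(f_\alpha))&\text{if }\alpha\in\cP'.\end{cases}$$
On $\cP\sqcup\cP'$, define $\alpha\leq\beta$ to mean $u_\alpha\perp v_\beta$.

\begin{lemma}\label{order}
This relation is transitive. It has the following properties, which also hold with $\cP$ and $\cP'$ exchanged.
\begin{enumerate}[label=(O\arabic*)]
\item For $\gamma,\delta\in\cP$, we have $\gamma\leq\delta$ if and only if $Y_1(\gamma)\subset Y_1(\delta)$.
\item For each $\gamma\in\cP$ there are open sets $O_1$ and $O_2$ such that, for all $\zeta\in\cP'$,
$$\zeta\leq\gamma\iff Y_1(\zeta)\cap O_2=\emptyset,\qquad\gamma\leq\zeta\iff Y_2(\zeta)\cap O_1=\emptyset.$$
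\item If $\gamma\ll\delta$ in $\cP$, then $\gamma\leq\zeta\ll\zeta'\leq\delta$ for some $\zeta,\zeta'\in\cP'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\Psi_*$ exchanges the roles of the two copies, so we may prove each statement for either one. By Lemmas~\ref{necessary} and~\ref{sufficient}(c), for balanced $u$ and $v$ and any $f\in G_0$,
\begin{equation}\label{criterion}
u(f)\perp v\iff|v|=0\text{ on }fY_1,\qquad u\perp v(f)\iff|u|=0\text{ on }fY_2.
\end{equation}
This gives (O1), and it gives (O2) with $O_1=\{|u_\gamma|>0\}$ and $O_2=\{|v_\gamma|>0\}$. If $\alpha\leq\zeta\leq\beta$ with $\zeta\in\cP'$, then $|u_\alpha|$ and $|v_\beta|$ vanish on $\zeta$. So $\alpha\leq\beta$, which proves transitivity.

For (O3), choose $\beta\in\cP$ with $\gamma\ll\beta\ll\delta$, and let $\epsilon$ be small. By Lemma~\ref{necessary}, there is $\zeta\in\cP'$ on which $|u_\beta|$ and $|v_\beta|$ are less than $\epsilon$. Apply Lemma~\ref{sufficient}(a) to each sign, and then (b). This gives $\hat u\in\cM_1$ within $C\epsilon$ of $u_\beta$ such that $\hat u\perp v_\zeta$.

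Now $\Psi_*\hat u$ is within $C\epsilon$ of $u(f_\beta)$, and $|u(f_\beta)|$ is positive on the compact set $Y_1(\gamma)$. For small $\epsilon$, the function $|\Psi_*\hat u|$ is also positive there. By Lemma~\ref{necessary}, $|\Psi_*v_\zeta|$ vanishes on $Y_1(\gamma)$. So $\gamma\leq\zeta$ by \eqref{criterion}. Similarly, $\zeta\leq\delta$. The same argument applies to a nearby parallel curve $\zeta'$.
\end{proof}

\subsection{From the order to points}

\begin{lemma}\label{reconstruct}
There is $F\in G$ such that, for each $\gamma\in\cP$, the curve $F\gamma$ is isotopic to $c$ and satisfies $\gamma\leq F\gamma$ as an element of $\cP'$.
\end{lemma}

\begin{proof}
For $\gamma$ in either copy, let $\zeta$ range over the other copy and put
$$L_1(\gamma)=\bigcup_{\zeta\leq\gamma}\inte Y_1(\zeta),\qquad L_2(\gamma)=\bigcup_{\gamma\leq\zeta}\inte Y_2(\zeta).$$
These sets are open, connected, and nonempty. Define $\wt L_i(\gamma)\subset\wt S$ in the same way, using $\wt Y_i(\zeta)$. We claim that
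\begin{equation}\label{adjoint}
\gamma\leq\zeta\iff L_1(\gamma)\cap Y_2(\zeta)=\emptyset.
\end{equation}
The forward direction follows from transitivity and (O1). For the converse, let $\gamma'\ll\gamma$. By (O3), we have $\gamma'\leq\zeta'\leq\gamma$ for some $\zeta'$. The hypothesis gives $\zeta'\leq\zeta$, so $\gamma'\leq\zeta$. The sets $Y_1(\gamma')$ exhaust the interior of $Y_1(\gamma)$, and so (O2) gives $\gamma\leq\zeta$.

By (O3), if $\gamma\ll\delta$, then $L_1(\gamma)$ and $L_2(\delta)$ have disjoint closures, and the closure of $\wt L_1(\gamma)$ lies in $\wt L_1(\delta)$.

We say that $\gamma,\delta\in\cP$ \emph{touch at} $p$ if $Y_1(\gamma)\cap Y_2(\delta)=\{p\}$. Then $\gamma\leq\delta$, and we put
$$E(\gamma,\delta)=\overline{L_1(\gamma)}\cap\overline{L_2(\delta)}.$$
Define $\wt E(\gamma,\delta)$ in the same way from the lifted sets.

\head{Step 1: $E(\gamma,\delta)$ is nonempty} Otherwise the two closures are disjoint continua, containing copies of $Y_1$ and $Y_2$. Collapsing these two copies to points gives a sphere, in which disjoint continua are separated by an annulus. So by \eqref{adjoint} and its counterpart, there are curves with $\gamma\leq\zeta\ll\zeta'\leq\delta$. Then (O3) and (O1) give $\gamma\ll\delta$, a contradiction.

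\head{Step 2: $\wt E(\gamma,\delta)$ is unchanged by isotopies fixing a neighborhood of $p$} First suppose that $\gamma'$ and $\delta$ also touch, and that $Y_1(\gamma')\subset Y_1(\gamma)\cup Y_1(\gamma'')$ for some $\gamma''\ll\delta$. We show that $E(\gamma',\delta)\subset E(\gamma,\delta)$.

If not, some point of $E(\gamma',\delta)$ has an open disk neighborhood $B$ that misses $L_1(\gamma)\cup L_1(\gamma'')$. This disk meets $L_1(\gamma')$, and it meets $Y_2(\zeta)$ for some $\zeta\in\cP'$ with $\delta\leq\zeta$. Choose $k$ supported in $B$ so that $Y_2(k\zeta)$ meets $L_1(\gamma')$. The set $Y_2(k\zeta)\subset Y_2(\zeta)\cup B$ still misses $L_1(\gamma)$ and $L_1(\gamma'')$. So $\gamma\leq k\zeta$ and $\gamma''\leq k\zeta$. By (O2) we get $\gamma'\leq k\zeta$, which contradicts \eqref{adjoint}.

Now let $(\gamma_t,\delta_t)$ be the image of the pair under an isotopy fixing a neighborhood of $p$. Fix $t$, and let $\gamma''\ll\delta_t$ be very close to $\delta_t$. For $r,r',s$ near $t$, the curves $\gamma_r$ and $\delta_s$ touch at $p$, and we have $\gamma''\ll\delta_s$ and $Y_1(\gamma_{r'})\subset Y_1(\gamma_r)\cup Y_1(\gamma'')$. So $E(\gamma_r,\delta_s)$ does not depend on $r$. By symmetry it does not depend on $s$.

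Choose $\zeta^-\ll\zeta^+$ in $\cP'$ with $\zeta^-\leq\gamma_s$ and $\delta_s\leq\zeta^+$ for all $s$ near $t$. Then $\wt E(\gamma_s,\delta_s)$ is the full preimage of $E(\gamma_s,\delta_s)$ in the strip between $\wt\zeta^-$ and $\wt\zeta^+$. So it too is nonempty and locally constant.

\head{Step 3: Partners} Call $p'\in\wt S$ a \emph{partner} of $p\in\wt S$ if, for all $\beta\in\cP$ and $i=1,2$,
$$p\in\inte\wt Y_i(\beta)\quad\Longrightarrow\quad p'\in\wt L_i(\beta).$$
We show that every $p$ has a partner. Let $\bar p$ be its image in $S$. Choose $\gamma$ and $\delta$ touching at $\bar p$, with $p\in\wt\gamma$, and take any $p'\in\wt E(\gamma,\delta)$.

Suppose that $p\in\inte\wt Y_1(\beta)$. Choose $k\in G_0$ with $k\gamma\ll\beta$. Both $p$ and $kp$ lie in $\inte\wt Y_1(\beta)$. After composing with an isotopy supported in $\inte Y_1(\beta)$, we may assume that $kp=p$ and that $k$ fixes a small disk about $\bar p$ pointwise. By the Birman exact sequence, $k$ is isotopic relative to this disk to a power of the twist about its boundary. We undo that twist near the disk. Then Step 2 gives $p'\in\wt E(k\gamma,k\delta)\subset\wt L_1(\beta)$. The case $i=2$ is symmetric.

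\head{Step 4: The homeomorphism} Exchanging $\cP$ and $\cP'$ gives the notion of a \emph{reverse partner}. For $p\in\wt S$, the intersection of all sets $\inte\wt Y_i(\beta)$ containing $p$ is the orbit $\Lambda_ip$. Indeed, $Y_i(\beta)$ can be moved off any point of $S$ other than $\bar p$, and translates of $\wt Y_i(\beta)$ by elements outside $\Lambda_i$ are disjoint from it.

Let $p'$ be a partner of $p$, and let $p''$ be a reverse partner of $p'$. If $p\in\inte\wt Y_1(\beta)$, then $p'\in\inte\wt Y_1(\zeta)$ for some $\zeta\leq\beta$. So $p''\in\wt L_1(\zeta)\subset\inte\wt Y_1(\beta)$. The same holds for the index 2. Hence $p''\in\Lambda_ip$ for both $i$, and so $p$ is itself a reverse partner of $p'$.

Now let $q\in\Lambda_ip$ have a partner $q'$. If $p'\in\inte\wt Y_i(\zeta)$, then $p$ and $q$ lie in $\wt L_i(\zeta)$, and so $q'\in\inte\wt Y_i(\zeta)$. Thus $q'\in\Lambda_ip'$. Since $\Lambda_1$ and $\Lambda_2$ generate $\Lambda$, taking partners defines a map $F:S\to S$. Reverse partners define its inverse.

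By construction, $F(\inte Y_i(\gamma))\subset L_i(\gamma)$, and the inverse map gives the opposite inclusion. Any two points of $S$ lie on opposite sides of some curve in $\cP$, so the sets $\inte Y_i(\gamma)$ generate the topology of the compact space $S$. Thus $F$ is an open bijection, and hence a homeomorphism.

The curve $F\gamma$ separates $L_1(\gamma)$ from $L_2(\gamma)$. These contain isotopic copies of $Y_1$ and $Y_2$, so $F\gamma$ is isotopic to $c$ and $Y_2(F\gamma)=S\setminus L_1(\gamma)$. Now \eqref{adjoint} gives $\gamma\leq F\gamma$.
\end{proof}

\subsection{Proof of the proposition}

\begin{proof}[Proof of Proposition~\ref{homeo}]
Let $F$ be given by Lemma~\ref{reconstruct}. Take $f\in G_0$, and put $\zeta=Ffc\in\cP'$. Since $fc\leq\zeta$, the function $|\Psi_*v_\zeta|$ vanishes on $fY_1$. By \eqref{criterion} we have $\Phi_*u(f)\perp v_\zeta$, and so $|\Phi_*u(f)|$ vanishes on $\zeta$. By \eqref{oncurve}, both maps $\Phi_*u^\pm(f)$ send $\wt\zeta$ to the point $\wt Y_2$.

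By Lemma~\ref{limit}, these maps are within $C(K)$ of $u^\pm(\Phi f)$. So the curve $\Phi(f)^{-1}\zeta$ satisfies the hypothesis of Lemma~\ref{push} with $r=C(K)$. It is therefore a bounded distance from $c$ in $\fc$.
\end{proof}

\section{Finishing the proof}\label{finish}

Two short lemmas remain. The first gives uniqueness.

\begin{lemma}\label{faithful}
If $F\in G$ satisfies $\sup_{f\in G_0}\dd(Ffc,fc)<\infty$, then $F$ is the identity.
\end{lemma}

\begin{proof}
The condition does not depend on the curve $c$, so the maps satisfying it form a normal subgroup $H$ of $G$. The group $G_0$ contains two independent loxodromic isometries $a$ and $b$ of $\fc$ \cite{BHW}. Then $\dd(ab^nc,b^nc)$ is unbounded, so $a\notin H$. Since $G_0$ is simple \cite{Anderson,Fisher}, we have $H\cap G_0=1$. So $H$ commutes with $G_0$. A homeomorphism that commutes with all homeomorphisms supported in disks is the identity.
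\end{proof}

The second lemma converts a bound in $\fc$ into a bound in $G$. It is related to the metric weak proper discontinuity studied by Hensel--Le Roux \cite{HL}.

\begin{lemma}\label{lift}
Let $\Phi$ be a $K$-quasi-isometry of $G$ with $\dd(\Phi(x)o,xo)\leq K$ for all $x$. Then $d(\Phi(x),x)\leq C(K)$ for all $x$.
\end{lemma}

\begin{proof}
Put $y=\Phi(x)$. By Proposition~\ref{descent}, it suffices to bound $d_Z(x,y)$ for proper domains with $\dd(\partial Z,xo)\leq K+1$. Fix $h\in G$ with $\dd(o,ho)\geq2K+10$, and put $x'=xh$ and $y'=\Phi(xh)$. Then $x'\approx x$ and $y'\approx y$.

The curves $x'o$ and $y'o$ are joined by a path of length at most $K$ that stays at distance at least 3 from $\partial Z$. Each curve of this path cuts $Z$ into disks. So boundedly many of its arcs form, together with $\partial Z$, a skeleton of $Z$. By Lemma~\ref{skeleton}, consecutive skeleta have markings at bounded distance. The first is near $p_Zx'$ and the last is near $p_Zy'$. So $p_Zx\approx p_Zx'\approx p_Zy'\approx p_Zy$.
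\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $\Phi$ be a $K$-quasi-isometry of $G$. By Proposition~\ref{cosets}, both $\Phi$ and a quasi-inverse descend to coarsely Lipschitz maps of $\Gamma$. So $\Phi$ induces a quasi-isometry of $\Gamma$, with constants depending only on $K$. By \cite[Theorem 1.1]{BKMM}, every such map is within $C(K)$ of left multiplication by a mapping class. After composing $\Phi$ with a left multiplication and changing it by a bounded amount, we may assume that $[\Phi x]=[x]$ for all $x$.

For $h\in G$, apply Proposition~\ref{homeo} to the map $x\mapsto h^{-1}\Phi(hx)$, which has the same constants as $\Phi$. We obtain $F_h\in G$ with
$$\dd(\Phi(x)c,F_hxc)\leq C(K)\qquad\text{for all }x\in hG_0.$$
For $f\in G_0$, we have $fh\in hG_0$, and $d(f,fh)$ does not depend on $f$. So $\dd(F_1fc,F_hfc)$ is bounded independently of $f$. By Lemma~\ref{faithful}, $F_h=F_1$ for every $h$. Lemma~\ref{lift}, applied to $F_1^{-1}\Phi$, now gives $d(\Phi(x),F_1x)\leq C(K)$ for all $x$.

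Finally, if left multiplication by $F$ is a bounded distance from the identity, then $F$ satisfies the hypothesis of Lemma~\ref{faithful}. This proves uniqueness, and $\eta$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary]
Let $\Psi$ be a quasi-inverse of $\Phi$. The maps $\Phi\circ h\circ\Psi$, for $h\in H$, are quasi-isometries of $G$ with uniform constants. Each is within a uniform distance of left multiplication by a unique $\rho(h)$. By uniqueness, $\rho$ is a homomorphism. When $X=H$, the point $\rho(h)\Phi(1)$ is a bounded distance from both $\rho(h)$ and $\Phi(h)$. So $\rho$ is a quasi-isometry.
\end{proof}

\end{document}
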